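\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand{\bbZ}{\mathbb{Z}}
\newcommand{\bbR}{\mathbb{R}}
\newcommand{\bbF}{\mathbb{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PSL}{\operatorname{PSL}}
\newcommand{\Stab}{\operatorname{Stab}}

\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Isomorphism and rigidity on trees]{Isomorphism and rigidity for horospherical and Cartan actions on trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

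\begin{abstract}
Let $G$ be a simple, boundary-transitive group of automorphisms of a biregular tree that has Tits' independence property or one of its usual weakenings, for instance $G=\Aut(T)$. We prove that, up to measurable isomorphism, the horospherical action on $G/\Gamma$ is the same for all lattices $\Gamma$, geometrically finite or not. The isomorphism can be chosen to commute with the geodesic flow as well, and such isomorphisms are generic among joinings. This is the opposite of Ratner's rigidity theorem. We also show that her theorems on invariant measures, equidistribution and orbit closures all fail on $G/\Gamma\times G/\Gamma$. In the last part, we prove that rigidity returns in rank two, with no linearity assumption. For irreducible lattices in products of two simple boundary-transitive groups, every measurable factor map between the Cartan actions is induced by isomorphisms of the trees. In particular, the Cartan action determines the lattice.
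\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a biregular tree with degrees $d_1,d_2\geq 3$, and write $\Aut(T)$ for the group of automorphisms of $T$ that preserve its bipartition. We call a subgroup $G\leq\Aut(T)$ \textbf{large} if it is closed, non-compact, topologically simple and transitive on the boundary $\partial T$. Given an end $\eta$, let $P=G_\eta$ be its stabilizer. The horospherical subgroup $H=G^0_\eta$ consists of the elements that fix a ray towards $\eta$, and $P=H\rtimes\langle a\rangle$ for a translation $a$ of length two. If $\Gamma\leq G$ is a lattice, then $H$ and $a$ act on $X=G/\Gamma$ much as the horocycle and geodesic flows act on a quotient of $\SL_2(\bbR)$.

Ciobotaru, Finkelshtein and Sert showed that this analogy goes a long way even when $G$ is not linear. In \cite{CFS1} they classified the $H$-invariant probability measures for a wide class of non-linear groups, and the orbit closures for geometrically finite $\Gamma$. In \cite{CFS2} they proved that dense orbits equidistribute for such lattices, and constructed other lattices for which mass escapes; see \cite{kwon} for exact computations on the Nagao quotient. Their positive results are the counterparts of theorems of Hedlund, Furstenberg, Dani and Dani--Smillie.

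In the classical theory, the decisive next step was Ratner's work on isomorphisms and joinings of horocycle flows \cite{ratner.rigidity,ratner.joinings}, which led to her general theorems on unipotent flows \cite{ratner.measure,ratner.top}. This article asks whether that step has a non-linear counterpart. For the standard non-linear groups acting on one tree, we show that rigidity fails completely. For products of two trees, we prove a rigidity theorem that holds for all large groups.

\subsection{Isomorphism of horospherical actions}

Ratner's rigidity theorem \cite{ratner.rigidity} says that two lattices in $\PSL_2(\bbR)$ with measurably isomorphic horocycle flows are conjugate, and that the isomorphism is algebraic. Over local fields, horospherical joinings are algebraic by Ratner \cite{ratner.padic} and Margulis--Tomanov \cite{MT} in characteristic zero, and by Einsiedler--Mohammadi \cite{EM} for arithmetic lattices in positive characteristic.

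Removing an edge cuts $T$ into two half-trees. We say that $G$ is \textbf{decomposable} if the product of their pointwise stabilizers is open in $G$; compare \cite{CRW}. Tits' independence property \cite{tits}, which is assumed in the measure classification of \cite{CFS1}, requires this product to be the whole stabilizer of the edge. Thus $\Aut(T)$ and the Burger--Mozes groups $U(F)^+$ \cite{BM1} are decomposable. So are the groups with one of the weaker properties $(P_k)$ of \cite{BEW}, such as the simple groups in Radu's classification \cite{radu}. Rank one algebraic groups are not decomposable.

Let $\Gamma,\Gamma'$ be lattices in $G$, and let $m,m'$ be the Haar probability measures on $X=G/\Gamma$ and $X'=G/\Gamma'$. A \textbf{joining} is a probability measure on $X\times X'$ with marginals $m$ and $m'$. The joinings invariant under the diagonal action of $P$ form a compact convex set $\cJ$.

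\begin{mthm}[Isomorphism]\label{thm.iso}
Let $G\leq\Aut(T)$ be large and decomposable, and let $\Gamma,\Gamma'$ be any two lattices in $G$. There is an isomorphism of probability spaces $\Phi:(X,m)\to(X',m')$ such that, for every $g\in P$,
\[
\Phi(gx)=g\Phi(x)\qquad\text{for almost every }x\in X.
\]
Moreover, the graphs of such isomorphisms form a residual subset of $\cJ$.
\end{mthm}

So $G$ has only one horospherical action on a finite volume quotient, up to isomorphism. Even together with the geodesic flow, this action does not see the covolume, the cusps, or the presence of a spectral gap (see \cite{BL}). In $\Aut(T_6)$, for example, one obtains the same action from a free uniform lattice, from $\PSL_2(\bbF_5[t])$, and from the lattices with escape of mass built in \cite{CFS2}.

The closest earlier results belong to the theory of measure-preserving endomorphisms. For a torsion-free uniform lattice, $a^{-1}$ acts on the quotient of $X$ by the stabilizer of a ray as a finite one-sided Markov shift with uniform branching. That this quotient does not depend on the lattice follows from work of Ashley--Marcus--Tuncel \cite{AMT} and Hoffman--Rudolph \cite{HR}. Our proof borrows the idea of matching two labelled trees by an automorphism, which is due to Vershik \cite{vershik} and underlies \cite{HR}. It also uses the Baire category method of Burton and Rothstein (see \cite{BKS}).

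The main step is a stability statement (Proposition \ref{prop.stability}): a map $X\to X'$ that nearly commutes with $P$ is close to a $P$-invariant joining. To prove it, we follow two points down the tree until they come close, and then correct one of them by an element supported on a half-tree. Corrections on disjoint half-trees do not interfere with each other. A linear group contains no such elements.

\subsection{Failure of Ratner's theorems}

The space $Z=X\times X'$ is a finite volume quotient of $G\times G$, and the diagonal copy of $H$ is the simplest analogue of a unipotent subgroup that is not horospherical. The group $H$ is the increasing union of the compact ray stabilizers $F_j$ of \S\ref{subsec.notation}. For $z\in Z$, let $\nu_{z,j}$ be the invariant probability measure on the orbit $F_jz$. A probability measure on $Z$ is \textbf{homogeneous} if it is the invariant measure on a closed orbit of a closed subgroup of $G\times G$.

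\begin{mthm}[Measures, equidistribution and orbit closures]\label{thm.failure}
Under the hypotheses of Theorem \ref{thm.iso}, let $H$ act diagonally on $Z$.
\begin{enumerate}
\item A residual subset of $\cJ$ consists of measures that are $H$-ergodic, have full support and are not homogeneous. The set $\cJ$ is the Poulsen simplex.
\item For $z$ in a residual subset of $Z$, the orbit $Hz$ is dense and every element of $\cJ$ is a limit point of the sequence $(\nu_{z,j})_{j\geq 0}$.
\item If $\Gamma=\Gamma'$, some $H$-orbit closure in $Z$ is not an orbit of any closed subgroup of $G\times G$ containing $H$.
\end{enumerate}
\end{mthm}

The non-convergent averages of \cite{CFS2} come from long excursions into a non-compact end of the quotient. The phenomena in Theorem \ref{thm.failure} occur for all lattices, including uniform ones.

\subsection{Rigidity in products of trees}

Now let $G=G_1\times G_2$, where $G_i\leq\Aut(T_i)$ is large. We do not assume that $G_i$ is decomposable, nor that it is linear. A lattice $\Gamma\leq G$ is \textbf{irreducible} if both of its projections are dense. Examples include irreducible arithmetic lattices and the finitely presented simple groups of Burger and Mozes \cite{BM2}.

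Let $a_i\in G_i$ be a translation of length two, let $M_i$ be the pointwise stabilizer of its axis, and put $M=M_1\times M_2$. The \textbf{Cartan action} is the action of $\langle a_1,a_2\rangle\simeq\bbZ^2$ on $\Omega=M\backslash G/\Gamma$, with the image of the Haar measure. The points of $\Omega$ are the $\Gamma$-orbits of parametrized flats $\ell:\bbZ^2\to T_1\times T_2$ whose origin has a prescribed type, and $a_i$ shifts the $i$-th parameter by two. For torsion-free uniform $\Gamma$, this is a two-dimensional subshift of finite type of the kind studied by Mozes \cite{mozes}.

\begin{mthm}[Rigidity]\label{thm.rigidity}
For $i=1,2$, let $G_i\leq\Aut(T_i)$ and $G_i'\leq\Aut(T_i')$ be large groups. Let $\Gamma\leq G_1\times G_2$ and $\Gamma'\leq G_1'\times G_2'$ be irreducible lattices, uniform or not. Suppose that $\Phi:\Omega\to\Omega'$ is a measure-preserving map with $\Phi\circ a_i=a_i'\circ\Phi$ almost everywhere, for $i=1,2$.

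Then there are a pair $\iota=(\iota_1,\iota_2)$ of tree isomorphisms $\iota_i:T_i\to T_i'$ and a vector $k\in\bbZ^2$ such that $\iota\Gamma\iota^{-1}\leq\Gamma'$ and
\[
\Phi(\Gamma\ell)=\Gamma'\,\iota\circ\ell(\,\cdot-k)\qquad\text{for almost every flat }\ell.
\]
If $\Phi$ is invertible, then $\iota\Gamma\iota^{-1}=\Gamma'$.
\end{mthm}

An isomorphism that commutes with the end stabilizers $P_1\times P_2$ descends to an isomorphism of the Cartan actions. Hence:

\begin{corollary}
If the actions of $P_1\times P_2$ on the quotients of $G_1\times G_2$ by two irreducible lattices are measurably isomorphic, then the lattices are conjugate under a pair of tree automorphisms.
\end{corollary}

By Theorem \ref{thm.iso}, all product lattices $\Gamma_1\times\Gamma_2$ give the same action when the $G_i$ are decomposable. For these groups, irreducibility therefore makes the difference between an action that forgets the lattice and one that determines it.

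Isomorphism rigidity is known for many algebraic actions of higher rank. See Kitchens--Schmidt \cite{KiS} and Katok--Katok--Schmidt \cite{KKS} for compact abelian groups, and the joining theorems of Einsiedler--Lindenstrauss \cite{EL} and Einsiedler--Lindenstrauss--Mohammadi \cite{ELM} for arithmetic quotients. We know of no earlier result of this kind for lattices in products of non-linear groups. As in Katok--Spatzier \cite{KaS}, our proof uses ergodicity in one direction to obtain a group of symmetries in the other. An entropy estimate shows that this group is doubly transitive on the boundaries of both $T_1$ and $T_1'$, and its maximal compact subgroups then identify the two trees.

\begin{remark}
Two cases are not settled here. We do not know what happens for a large group that is neither linear nor decomposable. We also do not know whether the action of $H_1\times H_2$ alone determines an irreducible lattice in a non-linear product.
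\end{remark}

Notation and basic facts are collected in \S\ref{sec.prelim}. Theorem \ref{thm.iso} is proved in \S\ref{sec.iso} and Theorem \ref{thm.failure} in \S\ref{sec.failure}. The proof of Theorem \ref{thm.rigidity} occupies \S\ref{sec.rigidity} and depends only on \S\ref{subsec.notation}.

\section{Preliminaries}\label{sec.prelim}

\subsection{Basic notation}\label{subsec.notation}

We use two results of Burger and Mozes.
\begin{itemize}
\item[(BM1)] \cite[Lemma 3.1.1]{BM1} For a closed subgroup of $\Aut(T)$, the following are equivalent: it is non-compact and transitive on $\partial T$; it is doubly transitive on $\partial T$; the stabilizer of each vertex is transitive on every sphere about that vertex.
\item[(BM2)] \cite[Proposition 4.2]{BM2} A large group has the Howe--Moore property: in a unitary representation without non-zero invariant vectors, all matrix coefficients vanish at infinity. In particular, its ergodic probability preserving actions are mixing.
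\end{itemize}

Let $G$ be large, and write $G_S$ for the pointwise stabilizer of $S\subset T$. Fix a geodesic line $(y_j)_{j\in\bbZ}$ that tends to $\eta$ as $j\to+\infty$ and to $\eta_-$ as $j\to-\infty$. Fix $a\in G$ with $ay_j=y_{j+2}$ (see \cite[\S 2.1]{CFS1}). Put
\[
v_j=y_{2j},\qquad Q=(d_1-1)(d_2-1),\qquad F_j=G_{[v_j,\eta)},\qquad F=F_0 .
\]
Then $F_j=a^jFa^{-j}$ and $H=\bigcup_jF_j$, and $M=\bigcap_jF_j$ is the pointwise stabilizer of the line.

A vertex is \textbf{below} $w$ if its ray to $\eta$ contains $w$. These vertices form a half-tree $D_w$, and $gD_w=D_{gw}$ for $g\in P$. For $j\geq 0$, the vertices of \textbf{level} $j$ are the $Q^j$ vertices below $v_0$ at distance $2j$ from it. By (BM1), $H$ is transitive on $\partial T\setminus\{\eta\}$, so $F$ is transitive on each level. Hence, if $u\in F$ is distributed according to the Haar probability measure, then $(u^{-1}v_{-j})_{j\geq0}$ is a uniformly random path down the levels.

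\subsection{Half-trees}

For a vertex $w$, set
\[
R_w=G_{T\setminus D_w},\qquad R_w^-=G_{D_w}.
\]
These compact groups fix $w$ and commute with each other. Conjugation by $g\in P$ carries them to $R_{gw}$ and $R^-_{gw}$. We have
\begin{equation}\label{eq.halftrees}
\begin{aligned}
&R_{w'}\subset R_w\ \text{ and }\ R_w^-\subset R^-_{w'} &&\text{if $w'$ is below $w$},\\
&R_{w'}\subset R_w^- &&\text{if } D_w\cap D_{w'}=\emptyset .
\end{aligned}
\end{equation}
Write $R=R_{v_0}\subset F$, $R^-=R^-_{v_0}$ and $O=RR^-$. Since $G$ is transitive on unoriented edges, it is decomposable if and only if $O$ is open.

In that case $R\neq\{1\}$. Indeed, $O\neq\{1\}$ because $G$ is not discrete. Moreover, $R^-$ is conjugate into $R$, by a high power of a translation whose axis lies in $D_{v_0}$.

\subsection{Lattices and joinings}\label{subsec.joinings}

\begin{lemma}\label{lem.free}
Let $\Gamma$ be a lattice in a large group $G$. Then $F$ acts freely on an invariant conull Borel subset of $X$, and each $F$-orbit has measure zero.
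\end{lemma}

\begin{proof}
The closed subgroup $P$ has uncountable index, so it is Haar null. This gives the second claim.

The number $s(x)=|\Stab_F(x)|$ is finite, and $s(ax)=|\Stab_{F_{-1}}(x)|\leq s(x)$. As $a$ preserves $m$, equality holds almost everywhere. Therefore, for almost every $x$, the group $\Stab_F(x)$ lies in every $F_{-j}$, and hence in $M$.

Since $m$ is $F$-invariant, Fubini's theorem shows that for almost every $x$ we have $\Stab_F(x)\subset u^{-1}Mu$ for almost every $u\in F$. Then $\Stab_F(x)$ fixes $D_{v_0}$ pointwise. Applying this to $a^{-j}x$, we see that $\Stab_{F_j}(x)$ fixes $D_{v_j}$. For $j\geq0$ this group contains $\Stab_F(x)$, and the half-trees $D_{v_j}$ exhaust $T$. So $\Stab_F(x)$ is trivial.
\end{proof}

The space of all joinings of $m$ and $m'$ is compact and metrizable in the weak topology. Since the marginals are fixed, $\lambda\mapsto\lambda(A\times A')$ is continuous on it for all Borel sets $A,A'$.

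For $r\geq1$, let $V_r$ be the pointwise stabilizer of the ball of radius $2r$ about $v_0$. Its orbits form a countable partition of $X'$ into compact open sets. Every neighbourhood of a joining contains one defined by finitely many of the functions $\lambda\mapsto\lambda(A\times A')$, where the sets $A'$ are $V_r$-orbits and $r$ is as large as we wish. For a Borel map $\Psi:X\to X'$, put
\[
E(\Psi,r)=\{(x,x') : x'\in V_r\Psi(x)\}.
\]
This is the disjoint union of the sets $\Psi^{-1}(A')\times A'$ over the $V_r$-orbits $A'$. Their measures are bounded by the summable numbers $m'(A')$, so $\lambda\mapsto\lambda(E(\Psi,r))$ is continuous as well.

\section{Isomorphism of horospherical actions}\label{sec.iso}

In this section $G$ is large and decomposable, and $\Gamma,\Gamma'$ are arbitrary lattices in $G$.

\subsection{Synchronization}

We say that $z,z'\in X'$ \textbf{agree below} $w$ if $z'\in R_w^-z$. Geometrically, a point $g\Gamma'$ defines a map $v\mapsto\Gamma'g^{-1}v$ from $T$ to $\Gamma'\backslash T$, and points that agree below $w$ define the same map on $D_w$. By \eqref{eq.halftrees}, agreement below $w$ implies agreement below every vertex of $D_w$. It is also unaffected if one of the points is moved by $R_{w'}$, where $D_{w'}\cap D_w=\emptyset$.

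\begin{lemma}\label{lem.sync}
Let $C\subset X'$ be compact and $G_{v_0}$-invariant, and let $\varepsilon>0$. For every sufficiently large $N$ there is a Borel map $\kappa:X'\times X'\to R$ such that:
\begin{enumerate}
\item $\kappa(z,z')=1$ whenever $z$ and $z'$ agree below $v_0$;
\item if $z,z'\in C$, then $z$ and $\kappa(z,z')z'$ agree below at least $(1-\varepsilon)Q^N$ vertices of level $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Call a pair $(z,z')$ \emph{$N$-good} if there is $\kappa\in R$ such that $z$ and $\kappa z'$ agree below at least $(1-\varepsilon)Q^N$ vertices of level $N$. The same $\kappa$ then works for every larger $N$.

We first show that almost every pair is $N$-good for some $N$. By (BM2), $a$ acts ergodically on $X'\times X'$. The set $\{(z,z'):z'\in Oz\}$ is open, so almost every forward orbit visits it. By Fubini's theorem, for almost every $(z,z')$ and almost every $u\in F$ there is $j\geq0$ with $a^juz'\in Oa^juz$. This means that
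\begin{equation}\label{eq.meet}
z'\in R_wR_w^-z
\end{equation}
for $w=u^{-1}v_{-j}$. Hence, for $N$ large, a proportion at least $1-\varepsilon$ of level $N$ lies below vertices of level at most $N$ that satisfy \eqref{eq.meet}. Let $\mathcal W$ be the set of highest such vertices. The half-trees $D_w$, $w\in\mathcal W$, are disjoint. Choose $\rho_w\in R_w$ with $z'\in\rho_wR_w^-z$ and put $\kappa=\prod_{w\in\mathcal W}\rho_w^{-1}$. Then $z$ and $\kappa z'$ agree below every $w\in\mathcal W$, so the pair is $N$-good.

Next, suppose that $\kappa$ works for $(z,z')$, and let $\rho_1,\rho_2\in R$ and $\sigma_1,\sigma_2\in R^-$. If $z$ and $\kappa z'$ agree below a vertex $w$ of level $N$, then $\rho_1\sigma_1z$ and $\rho_1\sigma_2\kappa z'$ agree below $\rho_1w$. Thus $\rho_1\kappa\rho_2^{-1}$ works for $(\rho_1\sigma_1z,\rho_2\sigma_2z')$, and being $N$-good depends only on the $(O\times O)$-orbit. These orbits have positive measure, so every pair is $N$-good for some $N$.

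The set $C\times C$ consists of finitely many such orbits, so one $N$ serves for all of it. Choose $\kappa$ at one point of each of these orbits, and extend it by the formula $\rho_1\kappa\rho_2^{-1}$, using a Borel section of the orbit map. Finally, set $\kappa=1$ outside $C\times C$, and redefine it to be $1$ on pairs that agree below $v_0$. This preserves (2).
\end{proof}

\subsection{Almost equivariant maps}

By an \textbf{$F$-map} we mean a Borel $F$-equivariant map from an $F$-invariant conull subset of $X$ to $X'$. The \textbf{defect} of an $F$-map $\Psi$ is
\[
m\{x:\Psi(ax)\neq a\Psi(x)\}.
\]
Since $F$ and $a$ generate $P$, an $F$-map of small defect nearly commutes with $P$.

\begin{lemma}\label{lem.graphs}
Let $\lambda$ be an $F$-invariant joining, let $h_1,\dots,h_p$ be $\lambda$-integrable Borel functions, and let $\varepsilon>0$. There is an $F$-map $\psi$ with
\begin{equation}\label{eq.approx}
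\Big|\int h_i(x,\psi(x))\,dm(x)-\int h_i\,d\lambda\Big|<\varepsilon\qquad(1\leq i\leq p).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{lem.free}, a conull subset of $X$ can be written as $F\times\Sigma$, where $\Sigma$ is a Borel transversal. The measure $m$ is then the product of the Haar measure and a non-atomic probability measure on $\Sigma$. We identify $\Sigma$ with $\bbR/\bbZ$ as a measure space.

In the coordinates $(u,s,x')\mapsto(us,ux')$, the measure $\lambda$ is the product of the Haar measure of $F$ and a measure on $\Sigma\times X'$. The latter is the image of Lebesgue measure on $(\bbR/\bbZ)^2$ under a Borel map $(s,t)\mapsto(s,\theta(s,t))$. For $h=h_i$, the function
\[
\hat h(s,t)=\int_Fh(us,u\theta(s,t))\,du
\]
is integrable, with integral $\int h\,d\lambda$.

For $n\in\mathbb N$ and $t\in\bbR/\bbZ$, define an $F$-map by $\psi_{n,t}(us)=u\theta(s,ns+t)$. Then
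\[
\int h(x,\psi_{n,t}(x))\,dm(x)=\int\hat h(s,ns+t)\,ds .
\]
As $n\to\infty$, the right-hand side converges to $\iint\hat h$ in $L^1(dt)$. This is clear for trigonometric polynomials, and the general case follows because the operators involved are contractions for the $L^1$-norms. So some $\psi_{n,t}$ satisfies \eqref{eq.approx}.
\end{proof}

\begin{lemma}\label{lem.defect}
Let $\lambda\in\cJ$, let $h_1,\dots,h_p$ be bounded Borel functions, and let $\varepsilon,\delta>0$. There is an $F$-map of defect less than $\delta$ that satisfies \eqref{eq.approx}.
\end{lemma}

\begin{proof}
By Lemma \ref{lem.free}, there is an $F$-invariant Borel set $B\subset X$ with $0<m(B)<\delta$. By ergodicity of $a$, the functions
\[
\tau(x)=\min\{j\geq0:a^{-j}x\in B\},\qquad t(x)=\min\{j\geq1:a^jx\in B\}
\]
are finite almost everywhere. The function $\tau$ is $F$-invariant, because $a^{-j}Fa^j\subset F$ for $j\geq 0$. Up to a null set, $X$ is the disjoint union of the sets
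\[
\{\tau=j\}=a^j\{x\in B:t(x)>j\},\qquad j\geq0 .
\]
Put $h_i^B(x,x')=1_B(x)\sum_{0\leq j<t(x)}h_i(a^jx,a^jx')$. Since $\lambda$ is $a$-invariant, $h_i^B$ is $\lambda$-integrable and has the same integral as $h_i$. Let $\psi$ be given by Lemma \ref{lem.graphs} for the functions $h_i^B$, and define
\[
\Psi(x)=a^{\tau(x)}\psi(a^{-\tau(x)}x).
\]
This is an $F$-map. We have $\Psi(ax)=a\Psi(x)$ unless $ax\in B$, so its defect is less than $\delta$. Finally, $\int h_i(x,\Psi(x))\,dm=\int h_i^B(x,\psi(x))\,dm$.
\end{proof}

\subsection{From almost equivariant maps to joinings}

The map $\Psi$ just constructed need not send $m$ to $m'$, and it does not commute with $a$. The next proposition removes both errors at once.

\begin{proposition}\label{prop.stability}
Let $0<\varepsilon<1/6$ and $r\geq1$. Let $C\subset X'$ be compact and $G_{v_0}$-invariant, with $m'(C)>1-\varepsilon$. There is $\delta>0$ with the following property. If $\Psi$ is an $F$-map of defect less than $\delta$ and $m(\Psi^{-1}C)>1-2\varepsilon$, then some $\lambda\in\cJ$ satisfies
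\[
\lambda(E(\Psi,r))\geq1-6\varepsilon .
\]
\end{proposition}

\begin{proof}
Choose $N\geq2r/\varepsilon$ and $\kappa$ as in Lemma \ref{lem.sync}, and put $\delta=\varepsilon/(2N)$.

\smallskip
\textit{First part: a target at each vertex.} Let $x\in X$ and let $w$ be a vertex of level $j$. Choose $u\in F$ with $u^{-1}v_{-j}=w$, and set
\begin{equation}\label{eq.target}
z_w=(a^ju)^{-1}\Psi(a^jux)\in X'.
\end{equation}
A different choice of $u$ multiplies $a^ju$ on the left by an element of $a^jF_{-j}a^{-j}=F$. Since $\Psi$ is an $F$-map, $z_w$ does not depend on this choice. For almost every $x$, all the $z_w$ are defined. For each $w$, fix one choice of $u$, independent of $x$, and write $g_w=a^ju$. Thus $g_w\in P$ and $g_ww=v_0$.

\smallskip
\textit{Second part: corrections.} Fix $n\geq2$. Given $(x,x')\in X\times X'$, put $x'_0=x'$ and define, for $0\leq s<n$,
\[
x'_{s+1}=\Big(\prod_{w\text{ of level }sN}\kappa_w\Big)x'_s,\qquad
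\kappa_w=g_w^{-1}\,\kappa(g_wz_w,\,g_wx'_s)\,g_w\in R_w .
\]
The factors in this product commute. Now let $x,x',u$ be independent, with laws $m$, $m'$ and the Haar measure of $F$. The point $x'_s$ lies in $Fx'$ and does not depend on $u$, so $ux'_s$ has law $m'$. In particular, the law $\lambda_n$ of $(ux,ux'_n)$ is an $F$-invariant joining.

\smallskip
\textit{Third part: the corrected point follows the targets.} Put $w_j=u^{-1}v_{-j}$. Fix $0\leq s\leq n-2$, and write $p=sN$ and $z=z_{w_p}$. Consider the following events:
\begin{itemize}
\item[(a)] $z_{w_j}=z$ for $p\leq j\leq p+2N$;
\item[(b)] $a^puz$ and $a^pux'_s$ both lie in $C$;
\item[(c)] $z$ and $x'_{s+1}$ agree below $w_{p+N}$.
\end{itemize}
By \eqref{eq.target}, we have $z_{w_{j+1}}=z_{w_j}$ exactly when $\Psi(a\,a^jux)=a\Psi(a^jux)$. As $a^jux$ has law $m$, the event (a) fails with probability at most $2N\delta=\varepsilon$. We have $a^puz=\Psi(a^pux)$, and $a^pux'_s$ has law $m'$. So (b) fails with probability at most $3\varepsilon$.

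Since $C$ is $F$-invariant, (b) says that $g_{w_p}z$ and $g_{w_p}x'_s$ lie in $C$. This depends only on $(x,x',w_p)$. Given these data, $w_{p+N}$ is uniformly distributed among the vertices of level $p+N$ below $w_p$. If (b) holds, Lemma \ref{lem.sync}(2) shows that $z$ and $\kappa_{w_p}x'_s$ agree below $w_{p+N}$ with conditional probability at least $1-\varepsilon$. The other corrections at level $p$ do not affect this agreement. Hence (a), (b) and (c) all hold with probability at least $1-5\varepsilon$.

Suppose that they hold. By (a), (c) and Lemma \ref{lem.sync}(1), we have $\kappa_{w_{p+N}}=1$, so $z$ and $x'_{s+2}$ still agree below $w_{p+N}$. All later corrections take place at levels at least $p+2N$. They therefore fix every vertex within distance $2(p+2N)$ of $v_0$. Now let
\begin{equation}\label{eq.range}
p+N+r\leq j\leq p+2N-r .
\end{equation}
The ball of radius $2r$ about $w_j$ lies below $w_{p+N}$ and within distance $2(p+2N)$ of $v_0$. So $x'_n=gz=gz_{w_j}$ for some $g\in G$ that fixes this ball. Applying $a^ju$ and using \eqref{eq.target}, we get $a^jux'_n\in V_r\Psi(a^jux)$. We have shown that
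\begin{equation}\label{eq.follow}
(a^j_*\lambda_n)(E(\Psi,r))\geq1-5\varepsilon
\end{equation}
whenever $j$ satisfies \eqref{eq.range} for some $0\leq s\leq n-2$.

\smallskip
\textit{Fourth part: averaging.} Let $\lambda$ be a limit point, as $n\to\infty$, of the joinings
\[
\frac1{nN}\sum_{j=0}^{nN-1}a^j_*\lambda_n .
\]
It is $a$-invariant. It is also $F$-invariant, since $a^j_*\lambda_n$ is invariant under $F_j\supset F$. So $\lambda\in\cJ$. At least $(n-1)(N-2r)$ of the $nN$ indices satisfy \eqref{eq.follow}. By the continuity noted in \S\ref{subsec.joinings},
\[
\lambda(E(\Psi,r))\geq(1-5\varepsilon)(1-2r/N)\geq1-6\varepsilon . \qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm.iso}}

For $n\geq1$, let $\mathcal U_n$ be the set of $\lambda\in\cJ$ such that $\lambda(E(\Psi,n))>1-2^{-n}$ for some Borel map $\Psi:X\to X'$. It is open by \S\ref{subsec.joinings}. We claim that it is dense.

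Let $\lambda_0\in\cJ$, $r\geq n$ and $0<\varepsilon<2^{-n}/6$. Take finitely many rectangles $A_i\times A_i'$, where each $A'_i$ is a $V_r$-orbit. Choose $C$ and $\delta$ as in Proposition \ref{prop.stability}. Apply Lemma \ref{lem.defect} to $\lambda_0$ and to the indicator functions of these rectangles and of $X\times C$. We obtain an $F$-map $\Psi$ of defect less than $\delta$ such that $m(\Psi^{-1}C)>1-2\varepsilon$ and
\[
|m(A_i\cap\Psi^{-1}A_i')-\lambda_0(A_i\times A'_i)|<\varepsilon\qquad\text{for all }i.
\]
Proposition \ref{prop.stability} gives $\lambda\in\cJ$ with $\lambda(E(\Psi,r))\geq1-6\varepsilon$, and so $\lambda\in\mathcal U_n$. On $E(\Psi,r)$, the conditions $x'\in A_i'$ and $\Psi(x)\in A_i'$ are equivalent. Hence
\[
|\lambda(A_i\times A_i')-\lambda_0(A_i\times A_i')|<7\varepsilon\qquad\text{for all }i,
\]
which proves the claim.

The compact set $\cJ$ is non-empty, since it contains $m\otimes m'$, and $\bigcap_n\mathcal U_n$ is residual in it. Let $\lambda$ belong to this intersection, with corresponding maps $\Psi_n$. By the Borel--Cantelli lemma, $\Psi_n(x)\to x'$ for $\lambda$-almost every $(x,x')$. So $\lambda$ is carried by the graph of the almost everywhere defined map $\Phi=\lim\Psi_n$.

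Exchanging $\Gamma$ and $\Gamma'$ gives a second residual set, on which $x$ is almost surely a function of $x'$. For $\lambda$ in both sets, $\Phi$ is an isomorphism of probability spaces. The invariance of $\lambda$ under $g\in P$ says that $\Phi(gx)=g\Phi(x)$ almost everywhere. \qed

\section{Failure of Ratner's theorems}\label{sec.failure}

\begin{proof}[Proof of Theorem \ref{thm.failure}]
(1) For a non-empty open set $U\subset Z$, the set $\{\lambda\in\cJ:\lambda(U)>0\}$ is open. It is dense because it contains $(1-t)\lambda+t\,m\otimes m'$ for all $\lambda\in\cJ$ and $0<t\leq1$. Together with Theorem \ref{thm.iso}, this shows that a generic $\lambda\in\cJ$ is the graph of an isomorphism and has full support.

Such a measure is $H$-ergodic, because $m$ is so by (BM2). Suppose that it is homogeneous under a closed subgroup $L$. As the support is full, $L$ is transitive on $Z$. Then $L$ has countable index in $G\times G$, so it is open. Hence $\lambda$ is absolutely continuous with respect to $m\otimes m'$, which is impossible for a graph.

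Since $m$ and $m'$ are $P$-ergodic, $\cJ$ is a closed face of the simplex of $P$-invariant probability measures on the one-point compactification of $Z$. It is thus a metrizable Choquet simplex. It has more than one point, and we have just seen that its extreme points are dense. These properties characterize the Poulsen simplex \cite{LOS}.

\smallskip
(2) Choose a dense sequence $(\lambda_i)$ in $\cJ$ of $H$-ergodic measures with full support. By the decreasing martingale theorem, $\nu_{z,j}\to\lambda_i$ for $\lambda_i$-almost every $z$, and in particular for a dense set of $z$. Each map $z\mapsto\nu_{z,j}$ is continuous. So the points $z$ for which $\lambda_i$ is a limit point of $(\nu_{z,j})$ form a dense $G_\delta$ set. For $z$ in the intersection of these sets, every element of $\cJ$ is a limit point. One of them is $m\otimes m'$, so $Hz$ is dense.

\smallskip
(3) Let $1\neq\rho\in R$. By ergodicity and Lemma \ref{lem.free}, there is $x\in X$ with dense $H$-orbit and $\rho x\neq x$. Let $Y$ be the closure of the $H$-orbit of $(x,\rho x)$. For $h\in H$ we have
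\[
h(x,\rho x)=\big(hx,(h\rho h^{-1})hx\big),\qquad h\rho h^{-1}\in R_{hv_0}\subset F .
\]
Thus $Y$ lies in the proper closed set $\{(z,uz):z\in X,\,u\in F\}$.

Each $F_nx$ is nowhere dense, so every $z\in X$ is a limit of points $h_nx$ with $h_n\in H\setminus F_n$. For such $h_n$, the half-trees $D_{h_nv_0}$ and $D_{v_n}$ are disjoint. Therefore $h_n\rho h_n^{-1}\in R^-_{v_n}$, and these elements tend to $1$. It follows that $Y$ contains the diagonal, and the inclusion is strict.

Suppose that $Y$ is an orbit of a closed subgroup $L\leq G\times G$ containing the diagonal copy of $H$. The orbit map $l\mapsto l(x,x)$ is open onto $Y$, and the stabilizer of $(x,x)$ is discrete. So $(g,g)\in L$ for all $g$ close to $1$. The group $U=\{g:(g,g)\in L\}$ is therefore open and non-compact. By (BM2) applied to $\ell^2(G/U)$, it has finite index, so $U=G$ by simplicity. Then $\{g:(1,g)\in L\}$ is a closed normal subgroup of $G$. Hence $L$ is either the diagonal subgroup or $G\times G$, and $Y$ is either the diagonal or $Z$. We have excluded both.
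\end{proof}

\section{Rigidity in products of trees}\label{sec.rigidity}

We keep the hypotheses of Theorem \ref{thm.rigidity}. The objects of \S\ref{subsec.notation} receive a subscript $i$ when they refer to $T_i$, and also a prime when they refer to $T'_i$. Put $G'=G'_1\times G'_2$, $X=G/\Gamma$, $X'=G'/\Gamma'$ and $Z=X\times X'$.

Irreducibility enters in two ways. First, each $G_i$ acts ergodically on $X$, and so it is mixing by (BM2). Second, $\Gamma\cap G_i$ is a discrete normal subgroup of $G_i$, hence trivial, and so $G_i$ acts freely on $X$. The same holds for $X'$.

\subsection{The symmetry group of the graph}

For $i=1,2$, set
\[
W_i=G_i\times G_i',\qquad N_i=M_i\times M_i',\qquad b_i=(a_i,a_i').
\]
The groups $W_1$ and $W_2$ commute, each acts freely on $Z$, and $b_i$ normalizes the compact group $N_i$. Let $\lambda$ be the $N_1N_2$-invariant probability measure on $Z$ that lifts the graph of $\Phi$. It has marginals $m$ and $m'$, it is invariant under $b_1$ and $b_2$, and it is carried by the $N_1N_2$-invariant set
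\[
Z_\Phi=\{(x,x'):M'x'=\Phi(Mx)\}.
\]

For $z\in Z$, consider the two sequences of measures
\[
\frac1n\sum_{j=0}^{n-1}\int_{N_2}\delta_{hb_2^{\pm j}z}\,dh .
\]
If both converge to the same probability measure, we denote it by $e_1(z)$. The Borel function $e_1$ is invariant under $N_2$ and $b_2$, and
\begin{equation}\label{eq.equivariance}
e_1(wz)=w\,e_1(z)\qquad(w\in W_1),
\end{equation}
where each side is defined if the other is. By Birkhoff's theorem, $e_1$ is defined $\lambda$-almost everywhere and gives the ergodic decomposition of $\lambda$ under $N_2\langle b_2\rangle$. We define $e_2$ by exchanging the two indices.

\begin{lemma}\label{lem.component}
There is a probability measure $\nu$ on $Z$ with marginals $m,m'$ such that the closed group $L=\Stab_{W_1}(\nu)$ has the following properties.
\begin{enumerate}
\item We have $e_1(z)\in N_1\nu$ for $\lambda$-almost every $z$, and $\lambda$ and $\nu$ agree on $N_1$-invariant Borel sets.
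\item The set $Y=\{z:e_1(z)=\nu\}$ is $\nu$-conull. If $w\in W_1$ and $z,wz\in Y$, then $w\in L$.
\item The group $L$ contains an element $b\in N_1b_1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The orbit $N_1e_1(z)$ depends only on the image of $z$ in $\Omega\times\Omega'$, and it is invariant under $b_2$. The graph of $\Phi$ is isomorphic to $\Omega$, on which $a_2$ is ergodic. Since the orbits of a compact group form a standard Borel space, $N_1e_1(z)$ is almost surely constant.

Take $\nu=e_1(z_0)$ for a typical point $z_0$. Then $\nu(Y)=1$, as for any ergodic decomposition. The marginals of $\nu$ are $m$ and $m'$ because $a_2$ and $a_2'$ are ergodic on $X$ and $X'$. As $\lambda$ is $N_1$-invariant, we have
\[
\lambda=\int e_1(z)\,d\lambda(z)=\int_{N_1}h\nu\,dh .
\]
This gives (1), and (2) follows from \eqref{eq.equivariance}.

For almost every $z$, both $e_1(z)$ and $e_1(b_1z)=b_1e_1(z)$ lie in $N_1\nu$. So $b_1h\nu=h'\nu$ for some $h,h'\in N_1$, and we take $b=h'^{-1}b_1h$.
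\end{proof}

\subsection{An entropy estimate}

In this subsection and the next we work with $T_1$ and $T_1'$, and drop the subscript $1$ from $y_j,v_j,\eta,Q,F_j$ and their primed versions. Put $K_j=F_j\times F_j'$. The element $b$ sends $v_j$ to $v_{j+1}$ and $v'_j$ to $v'_{j+1}$, so $K_j=b^jK_0b^{-j}$. Hence the index
\[
\Delta=[L\cap K_{j+1}:L\cap K_j]
\]
does not depend on $j$. Let $\Delta_-$ be the analogous index for the rays towards $\eta_-$ and $\eta_-'$.

\begin{lemma}\label{lem.entropy}
Both $\Delta$ and $\Delta_-$ are at least $\max(Q,Q')$.
\end{lemma}

\begin{proof}
We prove that $\Delta\geq Q$. The other inequalities follow by using the second marginal, or by replacing $b$ with $b^{-1}$.

For $p\leq q$, let $B_{p,q}\leq W_1$ be the pointwise stabilizer of the segments $[v_p,v_q]$ and $[v_p',v_q']$. Let $V$ be a compact open subgroup of $W_2$. The orbits of $B_{p,q}V$ form a countable partition of $Z$. For $n\geq0$, put
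\[
I_{n,V}(z)=-\log\frac{\nu(B_{-1,n}Vz)}{\nu(B_{0,n}Vz)}\geq0 .
\]
The element $b$ preserves $\nu$ and commutes with $V$, and $bB_{p,q}b^{-1}=B_{p+1,q+1}$. Therefore
\[
\sum_{j=0}^{n-1}I_{j,V}(b^jz)=-\log\frac{\nu(B_{-n,0}Vz)}{\nu(B_{0,0}Vz)} .
\]
By (BM1), the pointwise stabilizer of $[v_{-n},v_0]$ in $G_1$ has Haar measure at most a constant times $Q^{-n}$. Since $\nu$ projects to $m$, we get $\nu(B_{-n,0}Vz)\leq c_VQ^{-n}$. Fatou's lemma now gives
\[
\liminf_{n\to\infty}\frac1n\sum_{j=0}^{n-1}\int I_{j,V}\,d\nu\geq\log Q .
\]
We can thus choose subgroups $V^{(s)}$ decreasing to $\{1\}$ and integers $1\leq n_1<n_2<\cdots$ such that
\begin{equation}\label{eq.lower}
\int I_{n_s,V^{(s)}}\,d\nu\geq\log Q-1/s .
\end{equation}

Put $C_s=B_{0,n_s}V^{(s)}$ and $C_s^*=B_{-1,n_s}V^{(s)}$. The groups $C_s$ decrease to $K_0$. The group $C^*_s$ is the stabilizer of $(v_{-1},v_{-1}')$ in $C_s$, and its index is at most $QQ'$. The left-hand side of \eqref{eq.lower} is the conditional entropy of the partition into $C_s^*$-orbits, given the $\sigma$-algebra $\mathcal C_s$ generated by the $C_s$-orbits. The $\sigma$-algebras $\mathcal C_s$ increase to the $\sigma$-algebra $\mathcal K$ of $K_0$-invariant Borel sets.

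Let $Z_s$ be the set of points with trivial stabilizer in $C_s$. Stabilizers in $C_1$ are finite and $K_0$ acts freely, so the sets $Z_s$ increase to $Z$. Fix $t$, and choose a Borel map $c:Z_t\to C_t$ with $c(gz)=gc(z)$ for $g\in C_t$. Define a function with finitely many values by
\[
\beta(z)=c(z)^{-1}(v_{-1},v'_{-1})\quad\text{on }Z_t,
\]
and let $\beta$ be constant outside $Z_t$. For $z\in Z_t$ and $g\in C_t$, we have $\beta(gz)=\beta(z)$ if and only if $g$ fixes $(v_{-1},v'_{-1})$. So for $s\geq t$, the level sets of $\beta$ cut each $C_s$-orbit in $Z_t$ into its $C^*_s$-orbits. Writing $\mathrm H_\nu$ for conditional entropy, we obtain
\[
\int I_{n_s,V^{(s)}}\,d\nu\leq \mathrm H_\nu(\beta\mid\mathcal C_s)+\nu(Z\setminus Z_t)\log(QQ').
\]

By the martingale theorem, $\mathrm H_\nu(\beta\mid\mathcal C_s)\to \mathrm H_\nu(\beta\mid\mathcal K)$. By Lemma \ref{lem.component}(2), the conull set $Y$ meets each $K_0$-orbit in at most one $(L\cap K_0)$-orbit. On such an orbit $\beta$ takes at most $\Delta$ values, so $\mathrm H_\nu(\beta\mid\mathcal K)\leq\log\Delta$. Letting $s\to\infty$ in \eqref{eq.lower} and then $t\to\infty$, we conclude that $\log Q\leq\log\Delta$.
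\end{proof}

\subsection{Recovering the tree}

\begin{proposition}\label{prop.tree}
The group $L$ acts properly on $T_1$ and on $T_1'$, and doubly transitively on both boundaries. It is generated by $b$, the groups $L\cap K_j$, and their analogues for $\eta_-,\eta'_-$. There are an $L$-equivariant isomorphism $\jmath:T_1\to T_1'$ and an integer $k_1$ with $\jmath(y_j)=y'_{j+k_1}$ for all $j$.
\end{proposition}

\begin{proof}
\textit{First part: properness on $T_1$.} Choose a non-zero $M'$-invariant function $f'\in L^2(X')$ of mean zero, and put $f(x)=f'(\Phi(Mx))$. By Lemma \ref{lem.component}(1), $f(x)=f'(x')$ for $\nu$-almost every $(x,x')$. Hence
\[
\langle f\circ g,f\rangle=\langle f'\circ g',f'\rangle\qquad\text{for }(g,g')\in L .
\]
For $g$ in a small compact open subgroup $U\leq G_1$, the left-hand side has modulus at least $\|f\|^2/2$. As $G_1'$ is mixing on $X'$, this confines $g'$ to a compact set. So $L\cap(U\times G_1')$ is compact, and therefore so are the stabilizers in $L$ of the vertices of $T_1$.

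\smallskip
\textit{Second part: transitivity on $\partial T_1$.} Let $J_j$ be the pointwise stabilizer in $L$ of the ray $[v_j,\eta)\subset T_1$. These groups are compact and increasing, and $J_j=b^jJ_0b^{-j}$. Being compact, $J_0$ fixes a vertex $v'$ of $T_1'$. Since $J_0\subset J_n$, it also fixes $b^nv'$ for all $n\geq0$, and hence a ray towards $\eta'$. Thus
\begin{equation}\label{eq.commensurable}
L\cap K_0\subset J_0\subset L\cap K_q
\end{equation}
for some $q\geq0$. The index $[J_j:L\cap K_j]$ is therefore finite and independent of $j$. It follows that $[J_{j+1}:J_j]=\Delta$.

On the other hand, $[J_{j+1}:J_j]$ is the size of the orbit $J_{j+1}v_j$. This orbit is contained in the set of $Q$ vertices at distance two below $v_{j+1}$. By Lemma \ref{lem.entropy}, $\Delta=Q$. Consequently $[J_j:J_{j-n}]=Q^n$, and $J_j$ is transitive on the vertices at distance $2n$ below $v_j$, for every $n$. By compactness, it is transitive on the ends of $D_{v_j}$.

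So the stabilizer $L_\eta$ is transitive on $\partial T_1\setminus\{\eta\}$. The same holds for $\eta_-$, and $L$ is doubly transitive on $\partial T_1$. In particular $L_\eta=\langle b\rangle\bigcup_jJ_j$ is a maximal subgroup of $L$, and $L$ is generated by $L_\eta$ and $L_{\eta_-}$. With \eqref{eq.commensurable} and its analogue for $\eta_-$, this gives the stated generators.

\smallskip
\textit{Third part: the second tree.} The image of $L$ in $\Aut(T_1)$ is closed. By (BM1), the stabilizer $L_{v_0}$ is transitive on the spheres about $v_0$, so
\[
L=\bigcup_{n\geq0}L_{v_0}b^nL_{v_0}.
\]
Since $L_{v_0}$ is compact and $b$ acts on $T_1'$ as a translation, $L$ acts properly on $T_1'$. The second part now applies with the two trees exchanged, and shows that $L$ is doubly transitive on $\partial T_1'$.

\smallskip
\textit{Fourth part: the isomorphism.} In either tree, every compact subgroup of $L$ fixes a vertex. By (BM1), the stabilizer $L_v$ of a vertex $v$ fixes no other vertex. So $v\mapsto L_v$ is an equivariant bijection from the vertices onto the maximal compact subgroups of $L$. Composing the two bijections gives an equivariant bijection $\jmath$ between the vertices of $T_1$ and those of $T_1'$.

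The index $[L_v:L_v\cap L_w]$ is the cardinality of the sphere about $v$ through $w$, which increases strictly with the radius. So the neighbours of $v$ are the vertices $w\neq v$ that minimize this index, and $\jmath$ is an isomorphism of trees. It commutes with $b$, so it carries the oriented axis of $b$ in $T_1$ to the oriented axis of $b$ in $T_1'$.
\end{proof}

\subsection{Proof of Theorem \ref{thm.rigidity}}

Write $\nu_1,L_1,\jmath_1$ for the objects constructed above. Let $\nu_2,L_2,\jmath_2,k_2$ be those obtained by exchanging the two factors, and put $k=(k_1,k_2)$. The Borel set
\[
Z^*=\{z\in Z_\Phi:e_i(z)\in N_i\nu_i\text{ for }i=1,2\}
\]
is invariant under $N_1N_2$. By Lemma \ref{lem.component}(1), it is conull for $\lambda$, $\nu_1$ and $\nu_2$.

For $z\in Z^*$, write $e_i(z)=(g,g')\nu_i$ with $(g,g')\in N_i$, and put
\[
\jmath_i(z)=g'\jmath_ig^{-1},\qquad \jmath(z)=(\jmath_1(z),\jmath_2(z)).
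\]
This does not depend on the choice of $(g,g')$, because $\jmath_i$ is $L_i$-equivariant. Let $\mathbf y$ and $\mathbf y'$ be the parametrized flats formed by the base lines. Since $N_i$ fixes these lines,
\begin{equation}\label{eq.flats}
\jmath(z)\circ\mathbf y(\,\cdot-k)=\mathbf y'\qquad(z\in Z^*).
\end{equation}

\smallskip
\textit{First part: the two factors are compatible.} We claim that for each $l\in L_1$,
\begin{equation}\label{eq.hopf}
e_2(lz)=e_2(z)\qquad\text{for $\nu_1$-almost every }z .
\end{equation}
The elements with this property form a subgroup of $L_1$. It contains $b$, because $e_2$ is invariant under $N_1$ and $b_1$.

Suppose that $l\in L_1\cap K_q$ for some $q$. Then $b_1^{-j}lb_1^j\in K_{q-j}$, and these groups decrease to $N_1$. So for every $N_1$-invariant $f\in C_c(Z)$, we have
\[
f(b_1^{-j}lz)-f(b_1^{-j}z)\longrightarrow0\qquad(j\to+\infty).
\]
Thus $e_2(lz)=e_2(z)$ whenever both sides are defined, which is the case $\nu_1$-almost everywhere. For elements that fix rays towards $\eta_-$ and $\eta'_-$, we argue in the same way with the forward averages. By Proposition \ref{prop.tree}, this proves \eqref{eq.hopf}.

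It follows that for $w=(g,g')$ we have
\begin{equation}\label{eq.transport}
\jmath(wz)=g'\,\jmath(z)\,g^{-1}
\end{equation}
in two situations: when $w\in N_1N_2$ and $z\in Z^*$, and when $w\in L_i$, for $\nu_i$-almost every $z$. The first is immediate from the definition. For the second, with $i=1$ say, we almost surely have $\jmath_1(wz)=\jmath_1(z)=\jmath_1=g'\jmath_1g^{-1}$, and $\jmath_2(wz)=\jmath_2(z)$ by \eqref{eq.hopf}.

\smallskip
\textit{Second part: a $G$-equivariant map.} Let $\mathcal I$ be the locally compact space of pairs of isomorphisms $T_i\to T_i'$. The group $\Gamma'$ acts properly on it by composition, and $G$ acts on $\Gamma'\backslash\mathcal I$ by $g\cdot\Gamma'\iota=\Gamma'\iota g^{-1}$. For $z=(x,h'\Gamma')\in Z^*$, define
\[
\xi(z)=\Gamma'h'^{-1}\jmath(z)\in\Gamma'\backslash\mathcal I .
\]
Whenever \eqref{eq.transport} holds, we have $\xi(wz)=g\cdot\xi(z)$. In particular, $\xi(x,x')$ depends only on $x$ and $M'x'$. On $Z_\Phi$ the point $x$ determines $M'x'$. Hence $\xi(x,x')=\Xi(x)$ on $Z^*$, for a measurable $M$-equivariant map $\Xi:X\to\Gamma'\backslash\mathcal I$.

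The first marginal of $\nu_i$ is $m$. So for $(g,g')\in L_i$, we have $\Xi(gx)=g\cdot\Xi(x)$ for $m$-almost every $x$. The projection of $L_i$ to $G_i$ is doubly transitive on $\partial T_i$ and contains a translation of length two along the base line. Its product with $M_i$ is therefore all of $G_i$. We conclude that for every $g\in G$, we have $\Xi(gx)=g\cdot\Xi(x)$ almost everywhere.

By Fubini's theorem, the function $h\mapsto h^{-1}\cdot\Xi(h\Gamma)$ on $G$ is almost everywhere equal to a constant $\Gamma'\iota$. Replacing $h$ by $h\gamma$ with $\gamma\in\Gamma$ gives $\Gamma'\iota\gamma=\Gamma'\iota$. Thus $\iota\Gamma\iota^{-1}\leq\Gamma'$.

\smallskip
\textit{Third part: conclusion.} For $\lambda$-almost every $z=(h\Gamma,h'\Gamma')$, we have shown that $\Gamma'h'^{-1}\jmath(z)=\Gamma'\iota h^{-1}$. By \eqref{eq.flats},
\[
\Gamma'h'^{-1}\mathbf y'=\Gamma'\,\iota\circ h^{-1}\mathbf y(\,\cdot-k).
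\]
The point $Mh\Gamma\in\Omega$ is the $\Gamma$-orbit of the flat $\ell=h^{-1}\mathbf y$, and its image under $\Phi$ is the $\Gamma'$-orbit of $h'^{-1}\mathbf y'$. This is the required formula for $\Phi$.

Finally, let $\operatorname{vol}(\Gamma)=\sum_v|\Gamma_v|^{-1}$, where $v$ runs over representatives of the $\Gamma$-orbits of vertices of $T_1\times T_2$. This number is finite, it is unchanged under conjugation by $\iota$, and it is multiplied by the index on passing to a subgroup. Hence
\[
\operatorname{vol}(\Gamma)=[\Gamma':\iota\Gamma\iota^{-1}]\operatorname{vol}(\Gamma').
\]
If $\Phi$ is invertible, the same argument applied to $\Phi^{-1}$ gives $\operatorname{vol}(\Gamma')\geq\operatorname{vol}(\Gamma)$, so the index is one. \qed

\begin{thebibliography}{99}

\bibitem{AMT} Ashley, J., Marcus, B. and Tuncel, S. ``The classification of one-sided Markov chains'', Ergodic Theory Dynam. Systems 17 (1997): 269--295.

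\bibitem{BEW} Banks, C., Elder, M. and Willis, G. A. ``Simple groups of automorphisms of trees determined by their actions on finite subtrees'', J. Group Theory 18 (2015): 235--261.

\bibitem{BL} Bekka, B. and Lubotzky, A. ``Lattices with and lattices without spectral gap'', Groups Geom. Dyn. 5 (2011): 251--264.

\bibitem{BM1} Burger, M. and Mozes, S. ``Groups acting on trees: from local to global structure'', Publ. Math. IH\'ES 92 (2000): 113--150.

\bibitem{BM2} Burger, M. and Mozes, S. ``Lattices in product of trees'', Publ. Math. IH\'ES 92 (2000): 151--194.

\bibitem{BKS} Burton, R., Keane, M. and Serafin, J. ``Residuality of dynamical morphisms'', Colloq. Math. 84/85 (2000): 307--317.

\bibitem{CRW} Caprace, P.-E., Reid, C. D. and Willis, G. A. ``Locally normal subgroups of totally disconnected groups. Part II: compactly generated simple groups'', Forum Math. Sigma 5 (2017).

\bibitem{CFS1} Ciobotaru, C., Finkelshtein, V. and Sert, C. ``Measure rigidity for horospherical subgroups of groups acting on trees'', arXiv:1902.01300.

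\bibitem{CFS2} Ciobotaru, C., Finkelshtein, V. and Sert, C. ``(Non)-escape of mass and equidistribution for horospherical actions on trees'', arXiv:1910.14503.

\bibitem{EL} Einsiedler, M. and Lindenstrauss, E. ``Joinings of higher rank torus actions on homogeneous spaces'', Publ. Math. IH\'ES 129 (2019): 83--127.

\bibitem{ELM} Einsiedler, M., Lindenstrauss, E. and Mohammadi, A. ``Diagonal actions in positive characteristic'', Duke Math. J. 169 (2020): 117--175.

\bibitem{EM} Einsiedler, M. and Mohammadi, A. ``A joining classification and a special case of Raghunathan's conjecture in positive characteristic'' (with an appendix by K. Wortman), arXiv:1010.5490.

\bibitem{HR} Hoffman, C. and Rudolph, D. ``Uniform endomorphisms which are isomorphic to a Bernoulli shift'', Ann. of Math. 156 (2002): 79--101.

\bibitem{KKS} Katok, A., Katok, S. and Schmidt, K. ``Rigidity of measurable structure for $\bbZ^d$-actions by automorphisms of a torus'', Comment. Math. Helv. 77 (2002): 718--745.

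\bibitem{KaS} Katok, A. and Spatzier, R. J. ``Invariant measures for higher-rank hyperbolic abelian actions'', Ergodic Theory Dynam. Systems 16 (1996): 751--778.

\bibitem{KiS} Kitchens, B. and Schmidt, K. ``Isomorphism rigidity of irreducible algebraic $\bbZ^d$-actions'', Invent. Math. 142 (2000): 559--577.

\bibitem{kwon} Kwon, S. ``$K$-spherical horospherical averages on the Nagao quotient: tree combinatorics and exact discrepancy'', arXiv:2607.08704.

\bibitem{LOS} Lindenstrauss, J., Olsen, G. and Sternfeld, Y. ``The Poulsen simplex'', Ann. Inst. Fourier 28 (1978): 91--114.

\bibitem{MT} Margulis, G. A. and Tomanov, G. M. ``Invariant measures for actions of unipotent groups over local fields on homogeneous spaces'', Invent. Math. 116 (1994): 347--392.

\bibitem{mozes} Mozes, S. ``Actions of Cartan subgroups'', Israel J. Math. 90 (1995): 253--294.

\bibitem{radu} Radu, N. ``A classification theorem for boundary 2-transitive automorphism groups of trees'', Invent. Math. 209 (2017): 1--60.

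\bibitem{ratner.rigidity} Ratner, M. ``Rigidity of horocycle flows'', Ann. of Math. 115 (1982): 597--614.

\bibitem{ratner.joinings} Ratner, M. ``Horocycle flows, joinings and rigidity of products'', Ann. of Math. 118 (1983): 277--313.

\bibitem{ratner.measure} Ratner, M. ``On Raghunathan's measure conjecture'', Ann. of Math. 134 (1991): 545--607.

\bibitem{ratner.top} Ratner, M. ``Raghunathan's topological conjecture and distributions of unipotent flows'', Duke Math. J. 63 (1991): 235--280.

\bibitem{ratner.padic} Ratner, M. ``Raghunathan's conjectures for Cartesian products of real and $p$-adic Lie groups'', Duke Math. J. 77 (1995): 275--382.

\bibitem{tits} Tits, J. ``Sur le groupe des automorphismes d'un arbre'', in Essays on topology and related topics, Springer (1970): 188--211.

\bibitem{vershik} Vershik, A. M. ``Theory of decreasing sequences of measurable partitions'', St. Petersburg Math. J. 6 (1995): 705--761.

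\end{thebibliography}
\end{document}
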